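\documentclass{amsart}
\usepackage{amssymb}
\usepackage{fullpage}
\usepackage{paralist}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{asm}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\w}{\omega}
\newcommand{\e}{\varepsilon}
\renewcommand{\a}{\alpha}
\renewcommand{\l}{\lambda}
\newcommand{\bl}{\bar\lambda}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\fl}[1]{\lfloor #1\rfloor}
\newcommand{\cl}[1]{\lceil #1\rceil}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title[Exact quenched slowdown asymptotics]{Exact quenched slowdown asymptotics for ballistic random walk in a random environment in dimensions two and higher}
\author{Claude}
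\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a nestling random walk in a uniformly elliptic i.i.d.\ environment on $\Z^d$ that satisfies Sznitman's ballisticity condition (T) and has velocity $v$. For $d=1$, results of Gantert and Zeitouni and of Ahn and Peterson show that the normalized logarithm of the quenched slowdown probability oscillates between $0$ and $-\infty$. For $d\ge2$, only bounds on its iterated logarithm were known. We prove that there is no oscillation in any dimension $d\geq2$. There is a deterministic slowly varying sequence $\l_n$ such that $(n\l_n)^{-1}\log P_\w(X_n\cdot v<an\,v\cdot v)\to-(1-a)$ almost surely, for every $a\in(0,1)$. This gives a quenched large deviation principle on the segment where the usual rate function vanishes. The sequence $\l_n$ is a median of principal Dirichlet eigenvalues. It is asymptotic to the eigenvalue of the box $[-n,n]^d$ if and only if $d\ge3$. The main step is a regularity estimate for the law of the depth of a trap, which requires no smoothness of the law of the environment.
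\end{abstract}
\maketitle

\section{Introduction}

An environment on $\Z^d$ is a family $\w=\{\w_x\}_{x\in\Z^d}$ of probability vectors on the $2d$ unit steps. We write $\a$ for its law and $E_\a$ for the corresponding expectation. Given $\w$, the random walk in a random environment (RWRE) started at $x$ is the Markov chain with $X_0=x$ and
\[
P_\w^x(X_{n+1}=y+e\,|\,X_n=y)=\w_y(e).
\]
We call $P^x_\w$ the quenched law, and omit $x$ when $x=0$. The annealed law is the joint law $\P=\a(d\w)P_\w$ of the environment and the walk. Expectations are denoted by $E_\w^x$ and $\E$. The following assumptions are in force throughout.

\begin{asm}\label{asm:iid}
The dimension is $d\geq2$, the vectors $\w_x$ are i.i.d., and there is $\kappa>0$ such that $\w_x(e)\ge\kappa$ for all $x$ and $e$.
\end{asm}
\begin{asm}\label{asm:T}
Sznitman's condition (T) holds. That is, for all $u$ in some nonempty open set of directions and all $b>0$, the annealed probability of failing to exit the slab $\{-bL\le x\cdot u\le L\}$ on its positive side decays exponentially in $L$.
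\end{asm}
\begin{asm}\label{asm:nest}
The environment is plain nestling. That is, the origin is an interior point of the convex hull of the support of the local drift $\sum_e\w_0(e)e$.
\end{asm}
\begin{remark}
Under Assumptions \ref{asm:iid} and \ref{asm:T}, $X_n/n$ converges almost surely to a deterministic $v\neq0$ \cite{Szn01,Szn02}. According to the recent preprints \cite{OAI26} and \cite[Corollary 5]{RRSW26}, Assumption \ref{asm:T} follows from Assumption \ref{asm:iid} and directional transience. We do not use this.
\end{remark}

The sequence $X_n/n$ satisfies quenched and annealed large deviation principles \cite{Zer98,Var03}. In the nestling case both rate functions vanish on the whole segment $[0,v]$, because the walk can wait in a trap at a subexponential cost. The slowdown problem is to find the actual cost of moving with velocity $av$ for $0<a<1$.

In dimension one the answer depends on the root $s>1$ of $E_\a[(\w_0(-1)/\w_0(1))^s]=1$. Dembo, Peres and Zeitouni \cite{DPZ96} showed that the annealed slowdown probability is $n^{1-s+o(1)}$. Gantert and Zeitouni \cite{GZ98} found that the quenched one is $\exp(-n^{1-1/s+o(1)})$, and that $n^{-1+1/s}\log P_\w(X_n<anv)$ has upper limit $0$. Ahn and Peterson \cite{AP16} proved, under mild technical conditions, their conjecture that the lower limit is $-\infty$.

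Much less has been known for $d\ge2$. Sznitman \cite{Szn99,Szn00} related slowdowns to traps and to principal Dirichlet eigenvalues. He showed that the annealed slowdown probability lies between $e^{-C(\log n)^d}$ and $e^{-(\log n)^\gamma}$ for every $\gamma<2d/(d+1)$ \cite{Szn00,Szn01,Szn02}. Berger \cite{Ber12} reached every $\gamma<d$ when $d\ge4$, and Peretz \cite{Per22} obtained nearly sharp regeneration tails when $d=3$. For the quenched slowdown probability $p_n(\w)$, the bounds of \cite{Szn00,Ber12} have the form
\begin{equation}\label{eq:old}
n\,e^{-(\log n)^{1/\gamma}}\le-\log p_n(\w)\le n\,e^{-c(\log n)^{1/d}} .
\end{equation}
The two sides differ by a factor larger than any power of $\log n$. So these bounds do not give the order of $\log p_n$ or its dependence on $a$, and they do not decide whether the one-dimensional oscillation persists. We answer these three questions.

Let $Kf(x)=\sum_e\w_x(e)f(x+e)$ be the transition operator, and let $K_D$ be its restriction to a finite set $D$. The principal eigenvalue $\l(D)$ is one minus the spectral radius of $K_D$. Let $\Lambda_n=[-n,n]^d\cap\Z^d$, and let $\bl(n)$ be the smallest median of $\l(\Lambda_n)$. Define the deterministic sequences
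\[
k_n=\big\lfloor n\,\bl(n)^{\frac{d-1}{2d}}\big\rfloor,\qquad \l_n=\bl(k_n),\qquad \e_n=\frac{\log\log n}{(\log n)^{1-1/d}} .
\]

\begin{thm}\label{thm:main}
Let $\ell\in\R^d$ satisfy $v\cdot\ell>0$, and let $a\in(0,1)$. Then
\[
\log P_\w\big(X_n\cdot\ell<an\,v\cdot\ell\big)=-\big(1-a+O(\e_n)\big)\,n\l_n,\qquad\a\text{-a.s.}
\]
The sequence $\l_n$ is slowly varying, and $-\log\l_n$ is of order $(\log n)^{1/d}$.
\end{thm}

\begin{cor}\label{cor:ldp}
For $\a$-a.e.\ $\w$, the laws of $X_n/n$ under $P_\w$ satisfy a large deviation principle with speed $n\l_n$. The rate function equals $1-a$ at $av$ for $a\in[0,1]$, and is infinite elsewhere.
\end{cor}

The next theorem shows that the eigenvalue is itself asymptotically deterministic, and that dimension two is critical.

\begin{thm}\label{thm:eig}
\begin{enumerate}[(i)]
\item Almost surely, $\l(\Lambda_n)=(1+O(\e_n))\bl(n)$.
\item If $d\geq3$, then $\l_n/\bl(n)\to1$. If $d=2$, then $1\le\l_n/\bl(n)\le C$ and $\limsup_n\l_n/\bl(n)>1$.
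\item Almost surely, $\log P_\w(X_{2n}=0)=-(2+O(\e_n))\,n\,\bl(\fl{n\bl(n)})$.
\end{enumerate}
\end{thm}

All of these results rest on the following estimate. We think of $-\log\l(D)$ as the depth of the deepest trap in $D$.

\begin{thm}\label{thm:tail}
There is $C_1<\infty$ such that, for all large $h$ and all integers $L$ with $h^2\le L\le\exp(h^{1/3})$,
\[
\a\big(-\log\l(\Lambda_L)\ge h\big)\le\tfrac12\,\a\big(-\log\l(\Lambda_L)\ge h-C_1h^{1-d}\big).
\]
\end{thm}

\begin{remark}
\begin{enumerate}[(i)]
\item The window $h^{1-d}$ explains the contrast with \cite{AP16}. For $d=1$ the depth has an exponential tail and the window has constant size, so the depth of the best trap keeps fluctuating. For $d\ge2$ the window shrinks. Logarithmic asymptotics for the tail would not suffice here, even with the exact constant, since they would determine $\l_n$ only up to a factor $\exp(o((\log n)^{1/d}))$.
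\item A transversal displacement $R$ costs about $R^2/n$. So the walk can afford to look for a trap in a tube of length $n$ and width $n\sqrt{\l_n}$, whose volume is of order $k_n^d$. Only for $d=2$ does the loss of volume relative to $\Lambda_n$ affect the leading order.
\item The law of $\w_0$ is arbitrary within our assumptions, and may have finite support. We do not obtain a closed formula for $\l_n$. The power of $\log n$ in the error term of Theorem \ref{thm:eig}(i) is optimal; see Remark \ref{rem:sharp}.
\end{enumerate}
\end{remark}

\subsection{Notation and Background}
Constants $c,C$ may change from line to line. They depend only on $\a$, $\ell$ and $a$, unless we say otherwise. We write $|\cdot|$ for the sup norm. By symmetry we may assume that $v_1=|v|$. We call $x_1$ the \emph{level} of $x$, and $x^\perp=x-(x_1/v_1)v$ its transversal position, which we regard as a point of $\R^{d-1}$. The hitting times of level $j$ and of a site $z$ are $T_j$ and $T_z$, and the exit time from $D$ is $\sigma_D$.

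The eigenvalue $\l(D)$ is nonincreasing in $D$. For every $x\in D$, for some $x^*\in D$, and for all $t\ge0$,
\begin{equation}\label{eq:PF}
K_D^t(x,x)\le(1-\l(D))^t\le P_\w^{x^*}(\sigma_D>t).
\end{equation}
The first inequality follows from $K_D^t(x,x)^k\le K_D^{tk}(x,x)$. For the second, let $x^*$ maximize a nonnegative Perron eigenvector.

A time $n\geq1$ is a regeneration time if $X_k\cdot e_1<X_n\cdot e_1\le X_{k'}\cdot e_1$ whenever $k<n\le k'$. Let $\tau_1<\tau_2<\cdots$ be these times and let $\tau_0=0$. We call the paths $X_{[\tau_{k-1},\tau_k]}$ \emph{pieces}. Let $\mathcal R$ be the event that the walk never goes below its initial level. We use three known facts.
\begin{enumerate}
\item[(B1)] We have $\P(\mathcal R)>0$. Under $\P$ the pieces, translated to the origin, are independent, and all but the first have the law of the first under $\P(\,\cdot\,|\mathcal R)$ \cite{SZ99}. Their diameters have exponential tails and their durations have all moments \cite{Szn01,Szn02}. Moreover $\E[X_{\tau_2}-X_{\tau_1}]=\E[\tau_2-\tau_1]\,v$.
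\item[(B2)] Under $\P$, the process $n^{-1/2}(X_{\fl{nt}}-ntv)$ converges in law to a nondegenerate Brownian motion \cite{Szn00,Szn01}.
\item[(B3)] There is $\chi\in(0,1/2)$ with the following property. For two independent walks started at $0$ in a common environment, the annealed expected number of sites visited by both before time $n$ is at most $Cn^{1-\chi}$. See \cite[Section 7]{RS09}, and also \cite{BZ08} and \cite[Theorem 3.2]{BSS16}.
\end{enumerate}
By (B1) and the moment inequalities for sums of i.i.d.\ variables,
\begin{equation}\label{eq:mom}
\E|X_m-mv|^q\le C_q\,m^{q/2}\qquad\text{for all }q\ge2 .
\end{equation}
The walk visits no level below $n$ after time $\tau_n$, and $\E(\tau_n-Cn)^+\le C\sqrt n$. So (B3) gives
\begin{equation}\label{eq:int}
E_\a\sum_{z:\,0\le z_1<n}P_\w(T_z<\infty)^2\le Cn^{1-\chi}.
\end{equation}

The proof is organized as follows. In Section \ref{sec:steer} we show that the walk can be steered at a diffusive cost, and deduce that a trap of depth $h$ has width $O(h)$. In Section \ref{sec:tail} we prove Theorem \ref{thm:tail}. We find about $h^d$ atypical boxes of bounded size in the wall of such a trap, and show that their total influence on the depth is $O(h)$. Resampling one of them therefore gains a constant factor in probability and loses only $O(h^{1-d})$ in depth. In Section \ref{sec:large} we pass from small cubes to large sets, using a bound on tilted Green functions. In Section \ref{sec:slow} we deduce the slowdown asymptotics.

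\section{Quenched Steering and Escape Estimates}\label{sec:steer}

The goal of this section is the following proposition. It is important that $M$ is arbitrary.

\begin{prop}\label{prop:escape}
For all $\delta,M>0$ there is an integer $A$ such that the following holds for large $h$. With $\a$-probability at least $1-e^{-Mh^d}$, there is a site $y$ with $y_1=0$ and $|y|\le Ah$ such that
\[
P_\w^y\big(T_{\cl{\exp\sqrt h}}<T_{-A}\big)\ge e^{-\delta h}.
\]
\end{prop}

For a large integer $w$, a \emph{gate of width $w$} is a set $\Gamma(j,u,w)=\{x\in\Z^d:x_1=j,\ |x^\perp-u|\le w\}$, where $j\in\Z$ and $u\in\R^{d-1}$. Define
\begin{align*}
B_w(x)&=\{y\in\Z^d:-w<y_1-x_1<w^2,\ |y^\perp-x^\perp|<5w\},\\
\xi_w(x)&=\max_{|g|\le3w}\Big(-\log P^x_\w\big(X_{\sigma_{B_w(x)}}\in\Gamma(x_1+w^2,x^\perp+g,w)\big)\Big).
\end{align*}
The maximum involves at most $Cw^{d-1}$ distinct gates. The steering cost $\xi_w(x)$ depends only on the environment in $B_w(x)$, and ellipticity gives $\xi_w(x)\le Cw^2$.

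Our first lemma says that the cost is usually bounded. Its proof follows the method of \cite{BS02,BZ08,RS09,Ber12}, which controls martingale increments by intersections of two walks.

\begin{lem}\label{lem:steer}
There are $s_0<\infty$ and $\beta\in(0,1)$ such that, for large $w$ and every gate $\Gamma$ of width $w$,
\[
\a\Big(\max_{x\in\Gamma}\xi_w(x)>s_0\Big)\le e^{-w^\beta}.
\]
\end{lem}

\begin{proof}
By a union bound it is enough to treat $x=0$ and a single $g$ with $|g|\le3w$. Let
\[
S=\{x\in\R^d:x_1\ge0,\ x^\perp=\min(x_1/w^2,1)\,g\}\cup\{x\in\R^d:x_1\ge2w^2\}.
\]
For a path $\gamma$, put $\Phi(\gamma)=(1-\frac2w\sup_t\operatorname{dist}(\gamma_t,S))^+$, with distances taken in the norm $\max(|x_1|,|x^\perp|)$. If $\Phi(X)>0$, then the walk exits $B_w(0)$ through $\Gamma(w^2,g,w)$. So it suffices to show that $Z=E_\w\Phi(X)$ is at least $c$ outside an event of probability $e^{-w^c}$.

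Put $b=w^{\chi/(16d+16)}$ and $n=\fl{\sqrt w}$. Let $\mathcal E$ be the event that one of the first $3w^2+1$ pieces has diameter greater than $b$. Outside $\mathcal E$, the walk visits at most $Cb^d$ sites on each level below $3w^2$, and it never backtracks by more than $b$ from such a level. Let $\nu=E_\w[\tau_{3w^2};\mathcal E]$. This variable bounds both $P_\w(\mathcal E)$ and $\sum_{z_1<3w^2}P_\w(\mathcal E,T_z<\infty)$. By (B1) and Cauchy--Schwarz, $E_\a\nu\le Ce^{-cb}$.

By (B2), with annealed probability at least $c$ the walk stays within distance $w/4$ of the curve $tv+\min(tv_1/w^2,1)g$ for all $t\le3w^2/v_1$. This is uniform in $g$ by compactness. On this event and outside $\mathcal E$ we have $\Phi(X)\ge1/2$. Hence $E_\a Z\ge c_1$ for some $c_1>0$.

Let $\F_j=\sigma(\w_z:z_1<j)$. We now study the martingale $E_\a[Z|\F_j]$.

\emph{Step 1: a comparison.} Let $T'$ be the hitting time of a level $j\ge0$, or of a site on that level. Let $\tau$ be the first regeneration time strictly after $T'$. If $\gamma$ is a possible value of $X_{[0,\tau]}$, its endpoint $y=y(\gamma)$ has $y_1>j$. The event $\{X_{[0,\tau]}=\gamma\}$ says that the walk starts with $\gamma$ and then never goes below level $y_1$. Thus
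\begin{equation}\label{eq:regen}
P_\w(X_{[0,\tau]}=\gamma,\ X_{\tau+\cdot}\in\cdot\,)=P_\w(\gamma)\,P^y_\w(\mathcal R,\ X\in\cdot\,).
\end{equation}
The first factor is $\F_{y_1}$-measurable and the second is independent of $\F_{y_1}$. So, given $\F_{j+1}$ and $X_{[0,\tau]}$, the path $X_{\tau+\cdot}-X_\tau$ has law $\P(\,\cdot\,|\mathcal R)$.

Let $T\le T'$ be a stopping time that is finite exactly when $T'$ is. Define $Z_T$ like $Z$, except that on $\{T<\infty\}$ the increments after time $T$ are replaced by those of an independent path with law $\P(\,\cdot\,|\mathcal R)$. Attaching the same path at time $T$ or at time $\tau$ gives two ranges at Hausdorff distance at most $C\diam X_{[T,\tau]}$. Therefore, for every $\sigma$-field $\mathcal G\subset\F_{j+1}$,
\begin{equation}\label{eq:compare}
\big|E_\a[Z-Z_T\,|\,\mathcal G]\big|\le\E\big[\min\big(1,Cw^{-1}\diam X_{[T,\tau]}\big);\,T<\infty\,\big|\,\mathcal G\big].
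\end{equation}

\emph{Step 2: the increments.} Let $J$ be a multiple of $n$ in $[2w^2+b,3w^2)$. For $0\le i<J/n$ put $\Delta_i=E_\a[Z|\F_{(i+1)n}]-E_\a[Z|\F_{in}]$. Let $G$ be the event that $\nu$ and all the $E_\a[\nu|\F_j]$ are at most $w^{-10}$. Doob's inequality gives $\a(G^c)\le Ce^{-cb}$.

The variable $Z_0$ is constant, and $Z$ is within $\nu$ of the $\F_J$-measurable variable $E_\w\Phi(X_{[0,T_J]})$. Also $Z_{T_{in}}$ is $\F_{in}$-measurable. We apply \eqref{eq:compare} with $T=T'=0$, and with $T=T_{in}$, $T'=T_{(i+1)n}$. This shows that, on $G$,
\begin{equation}\label{eq:incr}
\Big|Z-E_\a Z-\sum_i\Delta_i\Big|\le\frac{Cb}w,\qquad\max_i|\Delta_i|\le\frac{Cnb}w\le Cw^{-\chi/8}.
\end{equation}

\emph{Step 3: the variances.} Fix $i$. Let $p=(p_z)$ be the vector of the probabilities $P_\w(T_z<\infty)$, indexed by the slab $in\le z_1<(i+1)n$. The variable $Z_{T_z}$ does not depend on $\w_z$. For each level $j$ of the slab, apply the Efron--Stein inequality to $E_\a[Z|\F_{j+1}]$ conditionally on $\F_j$, and use \eqref{eq:compare} with $T=T'=T_z$. Summing over $j$ and using Jensen's inequality, we get
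\[
E_\a[\Delta_i^2|\F_{in}]\le C\frac{b^2}{w^2}E_\a\big[\|p\|_2^2\,\big|\,\F_{in}\big]+2E_\a[\nu|\F_{in}].
\]
We have $\|p\|_2^2\le\|p\|_1\le Cnb^d+\nu$. Treating the cases $\nu\le1$ and $\nu>1$ separately gives
\[
\|p\|_2^2\le C(nb^d)^{1/2}\|p\|_2+Cnb^d\nu .
\]
Next take $T'=T_{in}$ in \eqref{eq:regen}, and separate the visits to the slab made before and after $\tau$. The former lie in a single piece. With $q^y_z=P^y_\w(\mathcal R,T_z<\infty)$ for $z$ in the slab, the triangle inequality gives
\[
\|p\|_2\le Cb^d+\nu+\sum_\gamma P_\w(\gamma)\,\|q^{y(\gamma)}\|_2 .
\]
Here $q^y$ is independent of $\F_{y_1}$, and $E_\a\|q^y\|_2\le Cn^{(1-\chi)/2}$ by \eqref{eq:int}. Moreover \eqref{eq:regen} shows that $\sum_\gamma E_\a[P_\w(\gamma)|\F_{in}]=1/\P(\mathcal R)$. Combining these estimates and summing over the at most $3w^2/n$ slabs, we find that on $G$
\begin{equation}\label{eq:var}
\sum_iE_\a[\Delta_i^2|\F_{in}]\le Cb^{2+2d}n^{-\chi/2}\le Cw^{-\chi/8}.
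\end{equation}

Finally, apply Freedman's inequality \cite{Fre75} to the supermartingale with increments $\min(-\Delta_i,Cw^{-\chi/8})$. With \eqref{eq:incr} and \eqref{eq:var}, it gives $\a(G,\ Z<c_1/2)\le\exp(-cw^{\chi/8})$.
\end{proof}

For a gate $\Gamma$ of width $w$, define its \emph{excess cost} $\eta(\Gamma)=\max_{x\in\Gamma}(\xi_w(x)-s_0)^+$. Call $w$ \emph{$\theta$-regular} if $E_\a e^{\theta\eta(\Gamma)}\le e^\theta$ for all gates of width $w$. By Jensen's inequality, this property is preserved when $\theta$ is decreased.

We next average the cost over many routes. Families of routes are used for a similar purpose in \cite{Szn01,Ber12}. A \emph{fan} with $N$ legs is a sequence $(j_i,u_i,\rho_i,w_i)_{0\le i\le N}$ with $\rho_i>0$, $j_0=0$ and
\[
j_{i+1}=j_i+w_i^2,\qquad w_{i+1}\in\{w_i,2w_i\},\qquad|u_{i+1}-u_i|\le w_i,\qquad|\rho_{i+1}-\rho_i|\le w_i .
\]
We always take $w_N=w_{N-1}$. Each $\zeta\in[-1,1]^{d-1}$ defines a \emph{route}, made of the gates $\Gamma_i(\zeta)=\Gamma(j_i,u_i+\rho_i\zeta,w_i)$. The walk \emph{follows} the route if, for each $i<N$, it goes on from its current point $x\in\Gamma_i(\zeta)$ to exit $B_{w_i}(x)$ through $\Gamma_{i+1}(\zeta)$. From any point of $\Gamma_0(\zeta)$, the quenched probability of this is at least
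\begin{equation}\label{eq:route}
\exp\Big(-s_0N-\sum_{i<N}\eta(\Gamma_i(\zeta))\Big).
\end{equation}

\begin{lem}\label{lem:fan}
Suppose that each width $w_i$ of a fan is $\theta_i$-regular, and that $0<\theta\le\frac12\theta_i(\rho_i/6w_i)^{d-1}$ for all $i<N$. Then for $t\ge0$,
\[
\a\Big(\min_\zeta\sum_{i<N}\eta(\Gamma_i(\zeta))\ge N+t\Big)\le e^{-\theta t}.
\]
\end{lem}

\begin{proof}
We use Finner's extension of H\"older's inequality \cite{Fin92}. Let $f_k\ge0$ be finitely many functions of independent coordinates, and let $q_k\ge0$. Suppose that, for each coordinate, the $q_k$ of the functions depending on it sum to at most $1$. Then $E\prod f_k^{q_k}\le\prod(Ef_k)^{q_k}$.

Choose $\zeta$ uniformly, and let $r_{i,\Gamma}$ be the probability that $\Gamma_i(\zeta)=\Gamma$. The variable $\eta(\Gamma_i(\zeta))$ can depend on $\w_y$ only if $j_i-w_i<y_1<j_{i+1}$ and $|y^\perp-u_i-\rho_i\zeta|<6w_i$. The first condition holds for at most two $i$, and the second has probability at most $(6w_i/\rho_i)^{d-1}$. So Finner's inequality applies to the functions $e^{\theta_i\eta(\Gamma)}$ with exponents $\theta r_{i,\Gamma}/\theta_i$. It gives $E_\a\exp(\theta\sum_{i,\Gamma}r_{i,\Gamma}\,\eta(\Gamma))\le e^{\theta N}$. The minimum over $\zeta$ is at most the average, so Markov's inequality finishes the proof.
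\end{proof}

\begin{lem}\label{lem:reg}
There are $\theta_*>0$ and $w_*$ such that every power of two $w\ge w_*$ is $\theta_*w^{\beta/8}$-regular.
\end{lem}

\begin{proof}
All widths in this proof are powers of two. By Lemma \ref{lem:steer} we can fix $w_*$ such that $E_\a\eta(\Gamma)\le1/2$ for all widths $w\ge w_*$. We claim that there is $w_{**}$ with the following property, for every $\theta\in(0,1]$. If $w>w_{**}$ and all widths in $[w_*,w)$ are $\theta$-regular, then $w$ is $\theta w^{\beta/8}$-regular.

The claim proves the lemma by induction. Indeed, for widths in $[w_*,w_{**}]$ the excess cost is bounded and has mean at most $1/2$. So these widths are $\theta_*w_{**}^{\beta/8}$-regular if $\theta_*$ is small.

To prove the claim, let $m$ be the power of two in $[w^{\beta/4},2w^{\beta/4})$, let $w'=w/(4m)$, and let $|g|\le3w$. We build a fan with $4m$ legs of width $w_*$, then $3m$ legs of each width strictly between $w_*$ and $w'$, and finally $16m^2-m$ legs of width $w'$. Then $j_N=w^2$ and $N\le17m^2$. Let $u_i=0$ until the last group of legs, during which $u_i$ moves at constant speed to $g$. Let $\rho_i=mw_*$ during the first group. During the group of width $\tilde w>w_*$, let $\rho_i$ move at constant speed from $m\tilde w/2$ to $m\tilde w$. This is a fan, and $mw_i/2\le\rho_i\le w/4$.

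A walk following any of its routes exits $B_w(0)$ through $\Gamma(w^2,g,w)$. The origin is joined to each $\Gamma_0(\zeta)$ by a path of length $Cm$ inside $B_w(0)$. We apply ellipticity, \eqref{eq:route}, and Lemma \ref{lem:fan} with parameter $\theta m/24$. After a union bound over starting points and targets, we obtain for every gate $\Gamma$ of width $w$
\[
\a(\eta(\Gamma)>t)\le Cw^{2d}e^{-\theta mt/48},\qquad t\ge Cm^2 .
\]
Put $\theta'=\theta w^{\beta/8}\le\theta m/96$. Lemma \ref{lem:steer} also gives $\a(\eta(\Gamma)>t)\le e^{-w^\beta}$ for all $t\ge0$. For $t\ge Cm^2$ we take the geometric mean of the two bounds. For $t<Cm^2$ we use the second bound and $\theta't\le Cw^{5\beta/8}$. In both cases $e^{\theta't}\a(\eta(\Gamma)>t)\le Cw^de^{-w^\beta/2}$. Hence
\[
E_\a e^{\theta'\eta(\Gamma)}=1+\theta'\int_0^{Cw^2}e^{\theta't}\a(\eta(\Gamma)>t)\,dt\le1+\theta'
\]
for large $w$. None of the requirements on $w$ involved $\theta$, so the claim holds.
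\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:escape}]
Fix a large integer $k_0$. We build a fan with $u_i=0$ and with $\cl{h/k^2}$ legs of width $2^k$, for $k_0\le k\le\cl{\sqrt h}$. During the $k$-th group, $\rho_i$ moves at constant speed from $2^{k-1}h/(k-1)^2$ to $2^kh/k^2$. Then $\rho_i/w_i\ge h/(2k^2)$ in that group. For large $h$ we have $N\le2h/k_0$ and $j_N\ge\cl{\exp\sqrt h}$.

Choose $k_0$ so that $2(s_0+1)/k_0\le\delta/2$ and
\[
\tfrac12\theta_*2^{k\beta/8}(12k^2)^{1-d}\ge2M/\delta\qquad\text{for all }k\ge k_0 .
\]
By Lemma \ref{lem:reg}, we may apply Lemma \ref{lem:fan} with $\theta=2Mh^{d-1}/\delta$ and $t=\delta h/2$. So with probability at least $1-e^{-Mh^d}$ there is a route for which \eqref{eq:route} is at least $e^{-\delta h}$. Put $A=2^{k_0}$. The first gate of the route lies in $\{y_1=0,\ |y|\le Ah\}$, and a walk following the route stays above level $-A$.
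\end{proof}

We record a consequence. The lower bound in it is Sznitman's na\"ive trap \cite{Szn00}.

\begin{cor}\label{cor:order}
There are $c_0,C_0>0$ such that, for large $h$ and $h^2\le L\le\exp(h^{1/3})$,
\[
e^{-C_0h^d}\le\a\big(\l(\Lambda_L)\le e^{-h}\big)\le\a\Big(\max_xE^x_\w\sigma_{\Lambda_L}\ge e^{h/2}\Big)\le e^{-c_0h^d}.
\]
\end{cor}

\begin{proof}
The middle inequality follows from \eqref{eq:PF}. Let $G(z)=\sum_tK^t_{\Lambda_L}(z,z)$. We apply Proposition \ref{prop:escape} with $\delta=M=1$ and with $ch$ in place of $h$, translated to $z+Ae_1$. From $z$ the walk can take $A$ steps in direction $e_1$, move within its level to the site $y$, and then leave $\Lambda_L$ without returning to level $z_1$. If $c$ is small, this shows that $G(z)\le e^{h/4}$ outside an event of probability $e^{-(ch)^d}$. Since $E^x_\w\sigma_{\Lambda_L}\le\sum_zG(z)$, a union bound gives the last inequality.

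By Assumption \ref{asm:nest} and compactness, for each direction the local drift has component at least $c$ in that direction with probability at least $c$. So with probability at least $e^{-CR^d}$, the drift has inward radial component at least $c$ at every $x$ with $0<|x|_2\le R$. On this event, a Taylor expansion shows that $f(x)=e^{c'|x|_2}$ satisfies $Kf\le f$ for $C\le|x|_2\le R$. By optional stopping and ellipticity, the walk from $0$ leaves the ball before returning to $0$ with probability at most $Ce^{-c'R}$. Taking $R=Ch$ and using \eqref{eq:PF}, we get $1/\l(\Lambda_L)\ge G(0)\ge e^h$.
\end{proof}

\section{The Tail of the Principal Eigenvalue}\label{sec:tail}

This section is devoted to Theorem \ref{thm:tail}. We write $\Lambda=\Lambda_L$, $\l=\l(\Lambda)$ and $H=-\log\l$. The proof involves a large integer $r$, which is fixed before $h\to\infty$. Constants $c_r,C_r$ may depend on $r$.

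Let $\psi$ and $\pi$ be the positive right and left eigenvectors of $K_\Lambda$ with eigenvalue $1-\l$. Normalize them by $\max\psi=1$ and $\langle\pi,\psi\rangle=1$, and put $\psi=0$ outside $\Lambda$. We work with
\[
U=1+\l-\psi .
\]
Its minimum is $\l$, and it takes its maximum $1+\l$ exactly on $\Lambda^c$. On $\Lambda$ we have $KU=U+\l\psi$, so $KU\le U+\l$ on all of $\Z^d$. It follows that, for neighbors $x,y$ and for every finite $D$,
\begin{equation}\label{eq:U}
U(y)\le\frac2\kappa\,U(x),\qquad U(x)\ge E^x_\w U(X_{\sigma_D})-\l E^x_\w\sigma_D .
\end{equation}

Let $Q_z=z+\Lambda_{2r^2}$, a cube containing $B_r(z)$, and let $m=h^dr^{-d-2}$. We use the following terms.
\begin{itemize}
\item A site $z$ is \emph{bad} if $\xi_r(z)>s_0$. This depends only on the environment in $Q_z$, and it has probability $p\le e^{-r^\beta}$.
\item A site $z$ is \emph{crowded} if there are at least $m$ bad sites within distance $r^2h$ of $z$.
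\item A site $x$ is \emph{steep} if it has a neighbor $y$ with $U(y)-U(x)\ge r^{-3}\max(U(x),e^{-h/2})$. Steep sites lie in $\Lambda$.
\item A \emph{wall} is a set $W$ of at least $2m$ bad sites, of diameter at most $r^2h$, such that $Q_z$ contains a steep site for every $z\in W$.
\end{itemize}
Theorem \ref{thm:tail} follows from the next four lemmas. The first two are deterministic, and bound the influence of a wall on the eigenvalue.

\begin{lem}\label{lem:surgery}
Let $\w'$ be any $\kappa$-elliptic environment that agrees with $\w$ outside $Q_z$, and let $\l'$ be its principal eigenvalue in $\Lambda$. Then $\l'\le\l+C_r\pi(x)U(x)$ for every $x\in Q_z\cap\Lambda$.
\end{lem}

\begin{lem}\label{lem:flux}
If $h$ is large and $H\ge h$, then $\sum_{x\text{ steep}}\pi(x)U(x)\le C_r\l H$.
\end{lem}

\begin{lem}\label{lem:wall}
Given $M$, for all large $r$ and then all large $h$, we have $\a(H\ge h\text{ and there is no wall})\le2e^{-Mh^d}$.
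\end{lem}

\begin{lem}\label{lem:crowd}
Let $\mathcal C$ be the number of crowded sites in $\Lambda_{2L}$. Given $M$, for all large $r$ and then all large $h$, we have $\a(\mathcal C>r^{8d}h^d)\le e^{-Mh^d}$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:tail}]
Let $M=C_0+1$. Fix $r$ so large that Lemmas \ref{lem:wall} and \ref{lem:crowd} apply and $p\,r^{9d+2}\le1/4$.

Suppose that $H\ge h$ and that $W$ is a wall. Note that $W\subset\Lambda_{2L}$. For each $z\in W$ choose a steep site $x_z\in Q_z$. No site is chosen more than $C_r$ times. By Lemma \ref{lem:flux}, at least $m$ sites $z\in W$ therefore satisfy $\pi(x_z)U(x_z)\le C_r\l Hh^{-d}$. For such a $z$, Lemma \ref{lem:surgery} shows that after any modification of $\w$ in $Q_z$ the new depth is at least
\[
H-\log(1+C_1Hh^{-d})\ge H(1-C_1h^{-d})\ge h-C_1h^{1-d}=:h' ,
\]
where $C_1$ depends on $r$. The modification changes the status of at most $C_r$ sites of $W$, so $z$ remains crowded.

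Let $A_z$ be the event that, for every $\kappa$-elliptic choice of the environment in $Q_z$, the depth is at least $h'$ and $z$ is crowded. This event depends only on the environment outside $Q_z$, so it is independent of the event that $z$ is bad. We have shown that if $H\ge h$ and a wall exists, then $A_z$ occurs for at least $m$ bad sites $z\in\Lambda_{2L}$. Taking expectations, and using Lemmas \ref{lem:wall} and \ref{lem:crowd},
\[
m\big(\a(H\ge h)-2e^{-Mh^d}\big)\le p\sum_{z\in\Lambda_{2L}}\a(A_z)\le p\,E_\a[\mathcal C;H\ge h']\le p\,r^{8d}h^d\,\a(H\ge h')+(5L)^de^{-Mh^d}.
\]
Thus $\a(H\ge h)\le\frac14\a(H\ge h')+CL^de^{-Mh^d}$. By Corollary \ref{cor:order}, the last term is at most $\frac12\a(H\ge h)$ for large $h$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:surgery}]
We may assume that $\l'>\l$. Let $B=Q_z\cap\Lambda$, which is a rectangle. Let $K'$ be the transition operator of $\w'$, and let $\pi'$ be the positive left eigenvector of $K'_\Lambda$ with $\pi'(x)=\pi(x)$. By the eigenvalue equations, each of $\pi$ and $\pi'$ changes by a factor of at most $1/\kappa$ between neighbors in $\Lambda$. So both are comparable to $\pi(x)$ on $B$. Using \eqref{eq:U},
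\[
(\l'-\l)\langle\pi',\psi\rangle=\langle\pi',(K_\Lambda-K'_\Lambda)\psi\rangle=\sum_{y\in B}\pi'(y)\,(K'-K)U(y)\le C_r\pi(x)U(x).
\]
It remains to show that $\pi'\ge c_r\pi$ on $D=\Lambda\setminus B$, because then $\langle\pi',\psi\rangle\ge c_r$. Let $\iota(y)=\sum_{u\in B}\pi(u)K(u,y)$ for $y\in D$, and define $\iota'$ from $\pi'$ and $K'$ in the same way. Then $\iota'\ge c_r\iota$. Since $\l'>\l$, the restrictions to $D$ satisfy
\[
\pi(1-\l-K_D)=\iota,\qquad\pi'(1-\l-K_D)\ge\iota' .
\]
As $K_\Lambda$ is irreducible, $K_D$ has spectral radius less than $1-\l$. So $(1-\l-K_D)^{-1}$ has nonnegative entries, and $\pi'\ge c_r\pi$ on $D$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:flux}]
Let $\phi(u)=u\log u$, and let $\mathcal J=K[\phi(U)]-\phi(KU)$. By Jensen's inequality, $\mathcal J\ge0$. If $x$ is steep and $y$ is the corresponding neighbor, then
\[
U(y)-KU(x)\ge U(y)-U(x)-\l\ge\tfrac12r^{-3}U(x).
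\]
Since $\phi''(u)=1/u$, Taylor's formula and \eqref{eq:U} give
\[
\mathcal J(x)\ge\kappa\,\frac{(U(y)-KU(x))^2}{2U(y)}\ge c_rU(x).
\]
Now put $g(t)=\phi(1+\l-t)-\phi(1+\l)$. Then $g(0)=0$ and $|g'|\le H$ on $[0,1]$. On $\Lambda$ we have $\mathcal J=K_\Lambda[g(\psi)]-g((1-\l)\psi)$. Because $\pi$ is a left eigenvector,
\[
\langle\pi,\mathcal J\rangle=\big\langle\pi,\ (1-\l)g(\psi)-g((1-\l)\psi)\big\rangle\le2\l H\langle\pi,\psi\rangle=2\l H.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:wall}]
Let $N=\cl{(M+1)/c_0}$ and $\delta=1/(12N)$. Let $A$ be given by Proposition \ref{prop:escape} for $\delta$ and $M+1$. None of these depends on $r$. We discard two events, each of probability at most $e^{-Mh^d}$.

The first is that the conclusion of Proposition \ref{prop:escape}, translated to $z$, fails for some $z\in\Lambda_{2L}$. The second is that there are $N$ disjoint slabs $D=\Lambda\cap\{j<x_1\le j'\}$, each with $\max_xE^x_\w\sigma_D\ge e^{h/2}$. By Corollary \ref{cor:order} and independence, the second event has probability at most $(CL)^{2N}e^{-Nc_0h^d}$. Assume from now on that neither event occurs, and that $H\ge h$. Put $k=\cl{(A+1)h/r}$.

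\emph{Step 1: $U$ grows by a factor $e^{\delta h}$ over a distance $O(h)$.} We claim that there are sites $x,y$ and $b\in[\frac14,\frac12]$ such that
\begin{equation}\label{eq:pair}
y_1-x_1=kr^2,\qquad|y^\perp-x^\perp|\le kr,\qquad U(x)\le e^{-bh},\qquad U(y)\ge e^{-(b-\delta)h}.
\end{equation}
For $0\le i\le N$, let $b_i=\frac12-3i\delta$ and $S_i=\{U\le e^{-b_ih}\}$. These are increasing nonempty subsets of $\Lambda$. Let $x^i$ be a point of $S_i$ of maximal level, and call this level $j_i$. Choose a site on level $j_i+kr^2$ whose transversal position is within $1$ of that of $x^i$. It lies in $\Lambda_{2L}$. Let $y^i$ be the site that Proposition \ref{prop:escape} provides there. The triple $(x^i,y^i,b_i)$ satisfies the first three conditions in \eqref{eq:pair}.

Suppose that the fourth condition fails for some $i<N$. Then $y^i\in S_{i+1}$, so $y^i$ lies in the slab $D_i=\Lambda\cap\{j_i<x_1\le j_{i+1}\}$. With probability at least $e^{-\delta h}$, the walk from $y^i$ passes level $L$ before it visits level $j_i$. In that case it exits $D_i$ at a site outside $S_{i+1}$. By \eqref{eq:U},
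\[
\l E^{y^i}_\w\sigma_{D_i}\ge e^{-\delta h}e^{-(b_i-3\delta)h}-e^{-(b_i-\delta)h}\ge e^{-h/2},
\]
so $E^{y^i}_\w\sigma_{D_i}\ge e^{h/2}$. The slabs $D_i$ are disjoint, so this cannot happen for all $i<N$. This proves \eqref{eq:pair}.

\emph{Step 2: the growth takes place at bad sites.} Let $f=\log\max(U,e^{-bh})$. By \eqref{eq:U}, $f$ is Lipschitz with a constant $C$, and $f(y)-f(x)\ge\delta h$. For each $u\in(3r\Z)^{d-1}$ with $|u|\le c\delta h$, consider the chain of gates
\[
\Gamma_i=\Gamma\big(x_1+ir^2,\ x^\perp+u+\tfrac ik(y^\perp-x^\perp),\ r\big),\qquad0\le i\le k .
\]
All these gates, for all $u$ and $i$, are disjoint. For large $r$ their union has diameter at most $r^2h$.

Fix $u$ and let $f_i=\min_{\Gamma_i}f$. If $c$ is small, then $f_k-f_0\ge\delta h/2$. Each increment $f_{i+1}-f_i$ is at most $Cr^2$, and $k(s_0+1)\le\delta h/4$ for large $r$. Hence
\begin{equation}\label{eq:jump}
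f_{i+1}-f_i>s_0+1
\end{equation}
for at least $c\delta h/r^2$ values of $i$.

Take such an $i$, and let $z$ minimize $U$ on $\Gamma_i$. If $z$ were not bad, then \eqref{eq:U} with $D=B_r(z)$ would give
\[
\min_{\Gamma_{i+1}}U\le e^{s_0}\big(U(z)+C_r\l\big)\le2e^{s_0+f_i},
\]
which contradicts \eqref{eq:jump}. So $z$ is bad. Also, $z$ is joined to $\Gamma_{i+1}$ by a path of length $Cr^2$ in $Q_z$, along which $f$ increases by more than $1$. One step of this path increases $f$ by at least $r^{-3}$. Since $b\le1/2$, the initial site of that step is steep.

Altogether we have found $c(\delta h/r)^{d-1}\delta h/r^2$ such sites $z$. This is at least $2m$ for large $r$, so they form a wall.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:crowd}]
Split the sites within distance $r^2h$ of $z$ into residue classes modulo $4r^2+1$. There are at most $(5r^2)^d$ classes. Each has at most $h^d$ sites, and these are bad independently. If $z$ is crowded, some class contains at least $r^{-5d}h^d$ bad sites. For large $r$ we have $p\le e^{-2}r^{-5d}$, so the binomial tail bound gives
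\[
\a(z\text{ is crowded})\le C_r\exp(-r^{-5d}h^d).
\]
Sites at mutual distances greater than $3r^2h$ are crowded independently. If $\mathcal C>r^{8d}h^d$ and $r$ is large, then $\Lambda_{2L}$ contains $N'=\cl{(M+1)r^{5d}}$ crowded sites separated in this way. This has probability at most $(C_rL^d)^{N'}e^{-(M+1)h^d}\le e^{-Mh^d}$.
\end{proof}

\section{The Principal Eigenvalue of Large Sets}\label{sec:large}

Put $L_n=\cl{(\log n)^{d+7}}$ and $\delta_n=(\log n)^{1/d-1}$, so that $\e_n=\delta_n\log\log n$. The main result of this section says that the eigenvalue of a large set is determined by its volume.

\begin{prop}\label{prop:large}
For each $q>0$ there is $C=C(q)$ such that the following holds for large $n$. Let $k\in[\sqrt n,n]$ be an integer, and let $D\subset\Lambda_n$ be deterministic.
\begin{enumerate}[(i)]
\item If $|D|\le k^d(\log n)^q$, then $\l(D)\ge(1-C\e_n)\bl(k)$ with probability at least $1-(\log n)^{-2}$.
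\item If $D$ contains at least $k^d(\log n)^{-q}$ disjoint translates of $\Lambda_{L_n}$, then with probability at least $1-(\log n)^{-2}$ one of them has principal eigenvalue at most $(1+C\e_n)\bl(k)$.
\item $-\log\bl(n)$ is of order $(\log n)^{1/d}$, and $0\le\log(\bl(k)/\bl(n))\le C\e_n+C\delta_n\log(n/k)$.
\end{enumerate}
\end{prop}

The walk is not reversible, so a bound on $\l(D)$ does not directly give a useful bound on $K_D^t(x,y)$. The next lemma provides one. We use it here and again in Section \ref{sec:slow}. From now on we normalize $\ell$ so that $v\cdot\ell=1$.

\begin{lem}\label{lem:green}
Let $n$ be large and let $0<\theta\le1/\log n$. With probability at least $1-n^{-2}$, the following holds. For all $D\subset\Lambda_{2n}$ and all $\mu\in[0,\theta(1-3\theta^{1/8})]$ with $e^\mu(1-\l(D))\le1-1/n$,
\[
\sum_{t\ge0}e^{\mu t-\theta(y-x)\cdot\ell}K_D^t(x,y)\le\exp\big(\theta^{-d-4}-\theta^2|y-x|\big),\qquad x,y\in D .
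\]
\end{lem}

\begin{proof}
Let $m=\fl{\theta^{-1/2}}$. Call $x$ \emph{slow} if $E^x_\w[(X_m-x)\cdot\ell]<m(1-\theta^{1/8})$. By \eqref{eq:mom}, the probability of this is smaller than any power of $\theta$.

Put $R=\theta^{-d-5}$ and $J=\cl{\theta^{-d-1}}$. Any set of $J$ sites contains at least $cJm^{-d}\ge c(\log n)^2$ sites at mutual distances greater than $2m$, and such sites are slow independently. The expected number of slow sites in a cube of radius $R$ is at most $1/e$. So such a cube contains $J$ slow sites with probability at most $e^{-c(\log n)^2}$. We may therefore assume that every cube of radius $R$ centered in $\Lambda_{2n}$ contains fewer than $J$ slow sites.

Give a path of length $t$ from $x$ to $y$ a \emph{weight} equal to its probability times $e^{\mu t-\theta(y-x)\cdot\ell}$. Weights multiply under concatenation. The paths of a given length $t\le m$ from any site have total weight at most $2$. The paths of length $m$ from a site that is not slow have total weight at most
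\[
\exp\big(\mu m-\theta m(1-\theta^{1/8})+C\theta^2m^2\big)\le e^{-4\theta^2m}.
\]
Call a path \emph{free} if it is not at a slow site at any time other than its first and last. By the two bounds above, the free paths of length $t$ from any site have total weight at most $Ce^{-4\theta^2t}$. So the free paths from $z$ to $z'$ have total weight at most $C\theta^{-2}e^{-4\theta^2|z-z'|}$. By \eqref{eq:PF}, the loops in $D$ based at a given site have total weight at most $n$.

Now decompose a path in $D$ from $z^0=x$ to $y$. Follow it to the first slow site $z^1$, then to its last visit to $z^1$, then to the next slow site $z^2$, and so on. This gives distinct slow sites $z^1,\dots,z^k$, a loop at each of them, and $k+1$ free paths, the last of which ends at $z^{k+1}=y$. Let $S=\sum_{i=0}^k|z^{i+1}-z^i|$. The sparsity of slow sites gives $S\ge R\fl{k/J}\ge\frac12k\theta^{-4}-R$. Since also $S\ge|y-x|$,
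\[
4\theta^2S\ge\theta^2|y-x|+\theta^2S+k\theta^{-2}-2\theta^{-d-3}.
\]
The sum of $e^{-\theta^2S}$ over all $z^1,\dots,z^k\in\Z^d$ is at most $(C\theta^{-2d})^k$. Hence the total weight of the paths in $D$ from $x$ to $y$ is at most
\[
C\theta^{-2}\exp\big(2\theta^{-d-3}-\theta^2|y-x|\big)\sum_{k\ge0}\big(Cn\theta^{-2d-2}e^{-\theta^{-2}}\big)^k .
\]
The series is at most $2$, because $\theta^{-2}\ge(\log n)^2$.
\end{proof}

\begin{cor}\label{cor:local}
For large $n$, with probability at least $1-n^{-2}$, every nonempty $D\subset\Lambda_n$ satisfies
\[
\l(D)\ge\min\Big\{(\log n)^{-2},\ \min_{x\in D}\l(x+\Lambda_{L_n})\Big\}-\frac1n .
\]
\end{cor}

\begin{proof}
We may assume that the right side is positive, and we write it as $1-e^{-\mu}$. Lemma \ref{lem:green} applies with $\theta=1/\log n$ and this $\mu$ to each cube $x+\Lambda_{L_n}$ with $x\in D$. So the paths from $x$, stopped on leaving this cube, have total weight at most $CL_n^d\exp(\theta^{-d-4}-\theta^2L_n)\le1/2$. Cut each path in $D$ at its successive exits from such cubes. This shows that the paths in $D$ have finite total weight. Hence $\sum_te^{\mu t}K_D^t$ converges, and $1-\l(D)\le e^{-\mu}$.
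\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:large}]
Let $F(h)=\a(\l(\Lambda_{L_n})\le e^{-h})$ and $h(k)=\max\{h:F(h)\ge k^{-d}\}$. When $h$ is of order $(\log n)^{1/d}$ we have $h^2\le L_n\le\exp(h^{1/3})$. So Corollary \ref{cor:order} shows that $h(k)$ is of order $(\log n)^{1/d}$, uniformly in $k\in[\sqrt n,n]$. For $h$ of this order, Theorem \ref{thm:tail} gives $F(h+C\delta_n)\le F(h)/2$. By iteration,
\begin{gather}
F(h(k)+C\e_n)\le k^{-d}(\log n)^{-q-3},\qquad F(h(k)-C\e_n)\ge k^{-d}(\log n)^{q+1},\label{eq:F}\\
0\le h(n)-h(k)\le C\delta_n(1+\log(n/k)).\label{eq:hk}
\end{gather}
The first bound in \eqref{eq:F}, a union bound and Corollary \ref{cor:local} prove (i) with $e^{-h(k)}$ in place of $\bl(k)$. The second bound and independence do the same for (ii). Both statements apply to $D=\Lambda_k$, with $q=d(d+8)$. Hence the median satisfies $\bl(k)=(1+O(\e_n))e^{-h(k)}$. This proves (i) and (ii), and with \eqref{eq:hk} it proves (iii).
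\end{proof}

Part (iii) shows that $\log(n/k_n)$ is of order $(\log n)^{1/d}$. Applying it again,
\begin{equation}\label{eq:ratio}
0\le\log\frac{\l_n}{\bl(n)}\le C\e_n+C(\log n)^{2/d-1}\le C .
\end{equation}
It also shows that $k_n$ and $k_N$ are of the same order when $N/2\le n\le N$, and that in this range
\begin{equation}\label{eq:slowvar}
\bl(n)=(1+O(\e_N))\bl(N),\qquad\l_n=(1+O(\e_N))\l_N .
\end{equation}
This proves the statements about $\l_n$ in Theorem \ref{thm:main}.

\begin{proof}[Proof of Theorem \ref{thm:eig}]
(i) Along powers of two, this follows from Proposition \ref{prop:large} and the Borel--Cantelli lemma. Monotonicity and \eqref{eq:slowvar} extend it to all $n$.

(ii) In view of \eqref{eq:ratio}, we only need to rule out $\l_n/\bl(n)\to1$ when $d=2$. The map $n\mapsto k_n$ decreases $\sqrt{\log n}$ by at least a constant. So it takes $n$ to a bounded value in $O(\sqrt{\log n})$ iterations. If $\bl(k_n)/\bl(n)\to1$, summing along these iterations would give $-\log\bl(n)=o(\sqrt{\log n})$. This contradicts Proposition \ref{prop:large}(iii).

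(iii) Let $k=\fl{n\bl(n)}$, $R=C'k$ and $R'=\fl{\e_nk}$, where $C'$ is a large integer. By (i) and Proposition \ref{prop:large}(iii), almost surely both $\l(\Lambda_R)$ and $\l(\Lambda_{R'})$ equal $(1+O(\e_n))\bl(k)$. Also $\bl(k)$ is of the same order as $\bl(n)$.

If the walk leaves $\Lambda_R$ and later returns to $0$, then its first piece has diameter greater than $R$. By (B1), Markov's inequality and Borel--Cantelli, the quenched probability of this is eventually at most $e^{-cR}\le e^{-3n\bl(k)}$. The other paths contribute at most $e^{-2n\l(\Lambda_R)}$, by \eqref{eq:PF}.

For the lower bound, the walk goes directly to the point $x^*$ of \eqref{eq:PF} for $\Lambda_{R'}$. It stays in $\Lambda_{R'}$ until time $2n-dR'$, and then follows a fixed path that is at $0$ at time $2n$. This has probability at least $\kappa^{2dR'}(1-\l(\Lambda_{R'}))^{2n}$.
\end{proof}

\begin{remark}\label{rem:sharp}
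The error in Theorem \ref{thm:eig}(i) cannot be replaced by $o(\delta_n)$. Indeed, each cube of radius $L_{2n}$ centered in $\Lambda_{2n}$ lies in one of $5^d$ fixed translates of $\Lambda_n$. So Corollary \ref{cor:local} gives $\a(\l(\Lambda_n)\le\bl(2n)+1/n)\ge5^{-d}/3$. On the other hand $-\log\bl(2^j)\ge cj^{1/d}$, so $\log(\bl(n)/\bl(2n))\ge c\delta_n$ for infinitely many $n$.
\end{remark}

\section{The Quenched Asymptotics of Slowdown Probabilities}\label{sec:slow}

In this section we prove Theorem \ref{thm:main} and Corollary \ref{cor:ldp}. We first record that sideways and forward deviations have at least a Gaussian cost.

\begin{lem}\label{lem:dev}
If $u\in\R^d$ and $v\cdot u\ge0$, then there are $c,C$ depending on $u$ such that
\[
\P\Big(\max_{t\le n}(X_t-tv)\cdot u\ge R\Big)\le Cne^{-cR^2/n},\qquad0\le R\le n .
\]
\end{lem}

\begin{proof}
Let $Y_k$ be the increment of $(X_t-tv)\cdot u$ over the $k$-th piece. By (B1), the $Y_k$ with $k\ge2$ are i.i.d., centered and square integrable. Since $v\cdot u\ge0$, their positive parts have exponential tails. So $\E e^{\theta Y_2}\le e^{C\theta^2}$ for small $\theta\ge0$. For $\tau_k\le t<\tau_{k+1}$, the quantity $(X_t-tv)\cdot u$ exceeds $Y_2+\dots+Y_k$ by at most $C$ times the sum of the diameters of pieces $1$ and $k+1$. Chernoff's bound and a union bound over $k\le n$ finish the proof.
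\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Recall that $v\cdot\ell=1$. Let $N$ be the power of two with $N/2<n\le N$, and write $\e=\e_N$. By \eqref{eq:slowvar} we may replace $\l_n$ by $\l_N$. We use the Borel--Cantelli lemma along powers of two, so all statements below hold for $\a$-a.e.\ $\w$ and all large $N$. Note that $\l_N=N^{-o(1)}$, and that $\l_N$ is smaller than any power of $\e$.

\emph{Upper bound.} Consider the tube $D=\{x\in\Lambda_N:|x^\perp|\le C_2N\sqrt{\l_N}\}$. Each coordinate of $\pm x^\perp$ has the form $x\cdot u$ with $v\cdot u=0$. So if $C_2$ is large, Lemma \ref{lem:dev} and Markov's inequality give
\[
P_\w(\sigma_D\le N)\le e^{-N\l_N}.
\]
By \eqref{eq:ratio} we have $|D|\le Ck_N^d$. Proposition \ref{prop:large}(i) then gives $\l(D)\ge(1-C_3\e)\l_N$ for a constant $C_3>0$.

Put $\theta=(1-2C_3\e)\l_N$ and $\mu=\theta(1-3\theta^{1/8})$. Then $e^\mu(1-\l(D))\le e^{-C_3\e\l_N}\le1-1/N$, so Lemma \ref{lem:green} applies with $N$ in place of $n$. It yields
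\[
P_\w(X_n\cdot\ell<an,\ \sigma_D>n)\le|D|\exp\big(\theta^{-d-4}-\mu n+\theta an\big)\le\exp\big(-(1-a-C\e)n\l_N\big).
\]
The two displays give the upper bound.

\emph{Lower bound.} We steer the walk to a deep trap and let it wait there. Let $w=\cl{(\e\l_N)^{-1/2}}$, which is larger than any power of $\log N$. By Lemma \ref{lem:steer}, $\xi_w(x)\le s_0$ for all $x\in\Lambda_N$. By Lemma \ref{lem:dev} and Markov's inequality,
\begin{equation}\label{eq:fast}
\max_{x\in\Lambda_N}P^x_\w\big((X_t-x)\cdot\ell>t+\e N\text{ for some }t\le N\big)\le e^{-c\e^2N}.
\end{equation}
Consider the set
\[
D'=\Big\{x\in\Z^d:\frac{aNv_1}8\le x_1\le\frac{aNv_1}4,\quad|x^\perp|\le\frac{aNv_1}{16w}\Big\}\subset\Lambda_N .
\]
It contains at least $cN^dw^{1-d}L_N^{-d}\ge k_N^d(\log N)^{-C}$ disjoint translates of $\Lambda_{L_N}$. By Proposition \ref{prop:large}(ii), one of them, say $Q$, has $\l(Q)\le(1+C\e)\l_N$. Let $x^*\in Q$ be as in \eqref{eq:PF}, and let $T=T_{x^*}$.

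Put $k=\fl{x^*_1/w^2}$, so that $|(x^*)^\perp|\le kw$. Let the walk follow the gates $\Gamma(iw^2,\frac ik(x^*)^\perp,w)$ for $0\le i\le k$, and then go to $x^*$ along a shortest path. This has probability at least
\[
\exp(-s_0k-Cw^2)\ge\exp(-C\e N\l_N).
\]
At every site $x$ on the way, and at every site of $Q$, we have $x\cdot\ell=x_1/v_1+x^\perp\cdot\ell\le aN/4+o(N)<an$. Let $G$ be the event that $T<\infty$, that $X_t\cdot\ell<an$ for $t\le T$, and that $X_t\cdot\ell\le t+\e N$ for $t\le\min(T,N)$. Since $\l_N=o(\e)$, subtracting \eqref{eq:fast} gives $P_\w(G)\ge\frac12\exp(-C\e N\l_N)$.

After time $T$, require the walk to stay in $Q$ for $t_0=\cl{(1-a)n+3\e N}$ steps, and then to avoid the event in \eqref{eq:fast}. If $n\le T+t_0$, we have already seen that $X_n\cdot\ell<an$. If $n>T+t_0$, then
\[
X_n\cdot\ell\le(T+\e N)+CL_N+(n-T-t_0+\e N)<an .
\]
By the strong Markov property and \eqref{eq:PF},
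\[
P_\w(X_n\cdot\ell<an)\ge\tfrac12P_\w(G)\,(1-\l(Q))^{t_0}\ge\exp\big(-(1-a+C\e)n\l_N\big).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ldp}]
Fix $\delta>0$. By Lemma \ref{lem:dev} and the tail of the diameter of the first piece, the annealed probability that $X_n/n$ is farther than $\delta$ from $[0,v]$ decays exponentially in $n$. By Borel--Cantelli the quenched probability does too, so it is negligible at speed $n\l_n$.

Almost surely, Theorem \ref{thm:main} holds for a fixed $\ell$ with $v\cdot\ell=1$ and for all rational $a\in(0,1)$. This gives the large deviation upper bound near every point of the compact set $[0,v]$, and hence for closed sets. For rational $0<a'<a''<1$, subtracting the probabilities for $a''$ and $a'$ gives
\[
\log P_\w(a'n\le X_n\cdot\ell<a''n)=-(1-a''+o(1))\,n\l_n .
\]
Letting $a',a''\to a$ and $\delta\to0$ gives the lower bound for every neighborhood of $av$ with $a\in[0,1]$.
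\end{proof}

\begin{thebibliography}{RRSW26}

\bibitem[AP16]{AP16} S.~W. Ahn and J.~Peterson, Oscillations of quenched slowdown asymptotics for ballistic one-dimensional random walk in a random environment, \emph{Electron. J. Probab.} 21 (2016); arXiv:1509.00445.

\bibitem[Ber12]{Ber12} N.~Berger, Slowdown estimates for ballistic random walk in random environment, \emph{J. Eur. Math. Soc.} 14 (2012), 127--174.

\bibitem[BS02]{BS02} E.~Bolthausen and A.-S. Sznitman, On the static and dynamic points of view for certain random walks in random environment, \emph{Methods Appl. Anal.} 9 (2002), 345--375.

\bibitem[BSS16]{BSS16} \'E.~Bouchet, C.~Sabot and R.~Soares dos Santos, A quenched functional central limit theorem for random walks in random environments under $(T)_\gamma$, \emph{Stochastic Process. Appl.} 126 (2016); arXiv:1409.5528.

\bibitem[BZ08]{BZ08} N.~Berger and O.~Zeitouni, A quenched invariance principle for certain ballistic random walks in i.i.d.\ environments, in \emph{In and Out of Equilibrium 2}, Birkh\"auser, 2008, 137--160.

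\bibitem[DPZ96]{DPZ96} A.~Dembo, Y.~Peres and O.~Zeitouni, Tail estimates for one-dimensional random walk in random environment, \emph{Comm. Math. Phys.} 181 (1996), 667--683.

\bibitem[Fin92]{Fin92} H.~Finner, A generalization of H\"older's inequality and some probability inequalities, \emph{Ann. Probab.} 20 (1992), 1893--1901.

\bibitem[Fre75]{Fre75} D.~A. Freedman, On tail probabilities for martingales, \emph{Ann. Probab.} 3 (1975), 100--118.

\bibitem[GZ98]{GZ98} N.~Gantert and O.~Zeitouni, Quenched sub-exponential tail estimates for one-dimensional random walk in random environment, \emph{Comm. Math. Phys.} 194 (1998), 177--190.

\bibitem[OAI26]{OAI26} OpenAI, Directional transience implies ballisticity, preprint, 2026, \url{github.com/openai/math}.

\bibitem[Per22]{Per22} T.~Peretz, Environment viewed from the particle and slowdown for ballistic RWRE in low dimensions, arXiv:2204.12238.

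\bibitem[RRSW26]{RRSW26} A.~F. Ram\'irez, L.~Rolla, C.~Sabot and W.~Weng, Local geometry of large deviations near the origin of random walks in random environment, arXiv:2612.31284.

\bibitem[RS09]{RS09} F.~Rassoul-Agha and T.~Sepp\"al\"ainen, Almost sure functional central limit theorem for ballistic random walk in random environment, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45 (2009), 373--420.

\bibitem[SZ99]{SZ99} A.-S. Sznitman and M.~Zerner, A law of large numbers for random walks in random environment, \emph{Ann. Probab.} 27 (1999), 1851--1869.

\bibitem[Szn99]{Szn99} A.-S. Sznitman, Slowdown and neutral pockets for a random walk in random environment, \emph{Probab. Theory Related Fields} 115 (1999), 287--323.

\bibitem[Szn00]{Szn00} A.-S. Sznitman, Slowdown estimates and central limit theorem for random walks in random environment, \emph{J. Eur. Math. Soc.} 2 (2000), 93--143.

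\bibitem[Szn01]{Szn01} A.-S. Sznitman, On a class of transient random walks in random environment, \emph{Ann. Probab.} 29 (2001), 724--765.

\bibitem[Szn02]{Szn02} A.-S. Sznitman, An effective criterion for ballistic behavior of random walks in random environment, \emph{Probab. Theory Related Fields} 122 (2002), 509--544.

\bibitem[Var03]{Var03} S.~R.~S. Varadhan, Large deviations for random walks in a random environment, \emph{Comm. Pure Appl. Math.} 56 (2003), 1222--1245.

\bibitem[Zer98]{Zer98} M.~Zerner, Lyapounov exponents and quenched large deviations for multidimensional random walk in random environment, \emph{Ann. Probab.} 26 (1998), 1446--1476.

\end{thebibliography}
\end{document}
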